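\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rdet}{rdet}
\DeclareMathOperator{\rtr}{rtr}
\newcommand{\dbar}{\bar\partial}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}

\title[Gluing formula for the holomorphic torsion]{A gluing formula for the holomorphic analytic torsion and its adiabatic decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a gluing formula for the holomorphic analytic torsion of a compact Hermitian manifold of any dimension $n\ge2$, cut along a strictly pseudoconvex hypersurface. The two pieces contribute the torsions of the $\dbar$-Neumann problem and of its dual. They interact only through the long exact cohomology sequence, which is infinite dimensional and has a zeta-regularized torsion. The remaining term depends only on the jet of the geometry along the hypersurface. We show that this term is zero for a product collar, and in that case we compute the adiabatic limit.
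\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $n\ge2$ with a Hermitian metric, which need not be K\"ahler. Fix an integer $p$ and a flat unitary vector bundle. By a $q$-form we mean a form of type $(p,q)$ with values in this bundle. We write $d=\sqrt2\,\dbar$, so that $d+d^*$ is a Dirac type operator with Laplacian $\Box=dd^*+d^*d$.

Let $L\ge0$ be an operator whose non-zero spectrum is discrete, and let $\lambda\ge0$. We continue $\sum_{\mu>0}(\mu+\lambda)^{-s}$ meromorphically, where $\mu$ runs over the non-zero eigenvalues of $L$. Then $-\log\Det(L+\lambda)$ is the coefficient of $s$ in its Laurent expansion at $s=0$. Thus the kernel of $L$ is always omitted. The holomorphic torsion of Ray and Singer [20] is given by
$$\log T(X)=\frac12\sum_q(-1)^{q+1}q\,\log\Det\Box_q. \eqno(1.1)$$

Let a real hypersurface $Y$ divide $X$ into compact pieces $X_-$ and $X_+$, and assume that $Y$ is strictly pseudoconvex as the boundary of $X_-$. Our subject is the decomposition of $T(X)$ into invariants of $X_-$, $X_+$ and $Y$.

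Let $u$ be the signed distance to $Y$, negative on $X_-$, and put $\sigma=\sqrt2\,\dbar u\wedge$. Let $\cT^q$ be the space of smooth $q$-forms along $Y$ that are killed by $\sigma^*$. A $q$-form $\alpha$ has a tangential part $\tau\alpha=\sigma^*\sigma\alpha|_Y\in\cT^q$ and a normal part $\nu\alpha=\sigma^*\alpha|_Y\in\cT^{q-1}$. We write $\tau_\pm,\nu_\pm$ when the side matters. Green's formula reads
$$(d\alpha,\beta)_{X_\mp}-(\alpha,d^*\beta)_{X_\mp}=\pm(\tau\alpha,\nu\beta)_Y. \eqno(1.2)$$
The tangential Cauchy--Riemann operator $b$ on $\cT$ is defined by $\tau d=b\tau$, and (1.2) gives $\nu d^*=-b^*\nu$.

Let $\Box_-$ be the Laplacian of the maximal closed extension of $d$ on $X_-$, and $\Box_+$ that of the minimal closed extension on $X_+$. Their boundary conditions are
$$\nu\alpha=\nu d\alpha=0\quad\text{for }\Box_-,\qquad \tau\alpha=\tau d^*\alpha=0\quad\text{for }\Box_+ .$$
The first is the $\dbar$-Neumann condition. The conjugate Hodge star turns the second into the $\dbar$-Neumann condition in degree $n-q$. These problems are not elliptic. Condition $Z$ of [11] holds except in degree $0$ for $\Box_-$ and degree $1$ for $\Box_+$. In these two \emph{exceptional} degrees the kernels are infinite dimensional.

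Under condition $Z$, Beals and Stanton [2] proved that
$$\sum_{\mu>0}e^{-t\mu}\sim\sum_{k\ge-2n}(a_k+a_k'\log t)\,t^{k/2}\qquad(t\to0), \eqno(1.3)$$
where $\mu$ runs over the eigenvalues. Their construction is local, so a flat unitary twist makes no difference. The alternating sum over $q$ of the left side is zero, so (1.3) also holds in the exceptional degrees. We can therefore define $T(X_\pm)$ by (1.1), with $\Box_\pm$ in place of $\Box$.

Let $\Pi,\Pi_\pm$ be the orthogonal projections onto $\Ker\Box$, $\Ker\Box_\pm$, and let $\cH,\cH_\pm$ be the spaces of smooth forms in these kernels, with their $L^2$ inner products. Forms on $X_\pm$ are extended by zero when necessary. There is a long exact sequence
$$\cdots\longrightarrow\cH^q_+\xrightarrow{\ i_q\ }\cH^q\xrightarrow{\ j_q\ }\cH^q_-\xrightarrow{\ \delta_q\ }\cH^{q+1}_+\longrightarrow\cdots. \eqno(1.4)$$
Here $i=\Pi$, $j=\Pi_-$, and $\delta\psi=\Pi_+de$ for any form $e$ on $X_+$ with $\tau e=\tau\psi$. All these maps have finite rank except $\delta_0$. We show in Lemma 3.1 that $\delta_0^*\delta_0$ has a zeta-determinant. Hence (1.4) has a torsion,
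$$\log T(\cH)=\frac12\sum_q(-1)^q\bigl\{\log\Det(i_q^*i_q)-\log\Det(j_qj_q^*)+\log\Det(\delta_q^*\delta_q)\bigr\}. \eqno(1.5)$$

Our first result is a formula of Burghelea--Friedlander--Kappeler type. For $f\in\cT^q$ let $\iota f$ be the current on $X$ defined by $(\iota f,\beta)=(f,\nu\beta)_Y$. Put
$$P_q(\lambda)f=\tau_+\,d^*(\Box+\lambda)^{-1}\iota f .$$
This is a classical pseudodifferential operator of order $0$ on $\cT^q$, a Bochner--Martinelli--Koppelman transform with a parameter. We also put $\Box_0=\Box_-\oplus\Box_+$ and
$$F(\lambda)=\sum_q(-1)^{q+1}q\,\bigl\{\log\Det(\Box_{0,q}+\lambda)-\log\Det(\Box_q+\lambda)\bigr\}.$$

Let $X'=X'_-\cup_YX'_+$ be a second such decomposition. Its objects are marked with a prime. We say that $X$ and $X'$ have \emph{the same jet along $Y$} if neighborhoods of $Y$ can be identified, together with the two sides and the flat bundles, so that the complex structures and the metrics agree to infinite order on $Y$.

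\begin{theorem}
Suppose that $X$ and $X'$ have the same jet along $Y$. For $\lambda>0$ the operators $P_q(\lambda)$ and $P_q'(\lambda)$ are invertible on $\cT^q$ and differ by a smoothing operator. There are a constant $a$ and a polynomial $w$ with $w(0)=0$ such that
$$F(\lambda)-F'(\lambda)=\sum_q(-1)^q\log\bigl|{\det}_{\rm Fr}\bigl(P_q(\lambda)P_q'(\lambda)^{-1}\bigr)\bigr|+a\log\lambda+w(\lambda),$$
where $\det_{\rm Fr}$ is the Fredholm determinant.
\end{theorem}

Letting $\lambda\to0$ leads to our main result.

\begin{theorem}
We have
$$\log T(X)=\log T(X_-)+\log T(X_+)+\log T(\cH)+c(Y),$$
where $c(Y)$ depends only on the jet of $X$ along $Y$.
\end{theorem}

\noindent\emph{Remark.} The jet leaves the global geometry very free. For example, every bounded strictly pseudoconvex domain in $\mathbb C^n$, with any Hermitian metric near its closure, occurs as $X_-$ in every $X$.

\medskip
We say that $Y$ has a \emph{product collar} if the metric near $Y$ is $du^2+g_Y$ and the flows of $\partial_u$ and $J\partial_u$ are holomorphic isometries. Here $J$ is the complex structure. Such metrics exist near the link of a quasi-homogeneous isolated singularity and near the unit circle bundle of a negative line bundle.

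\begin{theorem}
If $Y$ has a product collar, then $c(Y)=0$. That is,
$$T(X)=T(X_-)\,T(X_+)\,T(\cH).$$
\end{theorem}

For a product collar let $A=-\sqrt{-1}\,\mathcal L_{J\partial_u}$, where $\mathcal L$ is the Lie derivative, and define the tangential operator on $\bigoplus_q\cT^q$ by
$$B=(-1)^qA+b+b^*.$$
It is self-adjoint and elliptic, and $B^2$ preserves the degree. Let $\eta(s)$ be its eta function. Inserting $[-r,r]\times Y$ at $Y$ gives a complex manifold $X_r$, which we cut along $\{0\}\times Y$ into $X_{-,r}$ and $X_{+,r}$. Attaching half-infinite cylinders to $X_\pm$ gives $X_{\pm,\infty}$.

\begin{theorem}
Suppose that $Y$ has a product collar, that $B$ is invertible, and that $X_{\pm,\infty}$ carry no non-zero $L^2$-harmonic forms. Then
\begin{multline*}
\lim_{r\to\infty}\bigl\{\log T(X_r)-\log T(X_{-,r})-\log T(X_{+,r})\bigr\}\\
=\frac14\sum_q(-1)^q\log\Det\bigl(B^2|_{\cT^q}\bigr)+\frac{\log2}{2}\,\eta(0)-\frac12\frac{d\eta}{ds}(0).
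\end{multline*}
\end{theorem}

For the de Rham complex, formulas of the shape of Theorem 1.2 are due to L\"uck [18], Vishik [21], Br\"uning and Ma [7] and Lesch [16]. For the determinant of a Dirac Laplacian, the adiabatic decomposition was obtained by Park and Wojciechowski [19] and by Lee [15], under the hypothesis that we use in Theorem 1.4. An exact gluing formula was then found by Loya and Park [17]. These results on Dirac operators do not decompose $T(X)$, because the APS and Calder\'on conditions mix the degrees, whereas (1.1) weights them differently. The Dirichlet condition of [8] respects the degrees, but it is not compatible with $d$.

As far as we know, gluing formulas for the holomorphic torsion along a real hypersurface were available only for $n=1$; see Wentworth [22]. In higher dimensions there are formulas for complex immersions [4] and for degenerating families [3]. The closest result is Epstein's gluing formula [10] for the holomorphic Euler characteristic along a strictly pseudoconvex hypersurface. Theorem 1.2 is a counterpart of it for determinants.

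To prove Theorem 1.1 we differentiate in $\lambda$, as in Forman [12], in [8] and in \S2 of [15]. We compare two manifolds throughout, so that the non-elliptic operators on $Y$ enter only through Fredholm determinants. The new point is the behavior at $\lambda=0$. The residue of $P(\lambda)^{-1}$ is $\delta^*\delta$, and the rest of $P(0)$ becomes a chain map of $(\cT,b)$ after an explicit correction of finite rank. Its determinants in the different degrees then cancel. We do not prove that $c(Y)$ is in general the integral of a local density.

\section{Proof of Theorem 1.1}

Let $\cA$ be the Fr\'echet space of forms that are smooth up to $Y$ on each side. On $\cA$ the operators $d,d^*,\Box$ act on each side separately. The distributional differential on $X$ is denoted by $d_X$. By (1.2),
$$d_X\alpha=d\alpha+\iota(\tau_+\alpha-\tau_-\alpha),\qquad d_X\iota=-\iota b. \eqno(2.1)$$
Put $R=(\Box+\lambda)^{-1}$ and $R_0=(\Box_0+\lambda)^{-1}$. By the transmission property, $R$ is a meromorphic family of continuous operators on $\cA$. A dot denotes $\partial_\lambda$.

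\begin{lemma}
$R_0$ is a meromorphic family of continuous operators on $\cA$. At $\lambda=0$ it has a simple pole with residue $\Pi_-\oplus\Pi_+$.
\end{lemma}

\begin{proof}
In a non-exceptional degree, Kohn's theorem [11] says that $(\Box_\pm+1)^{-1}$ maps $H^s$ to $H^{s+1}$ for every integer $s\ge0$. So this operator is compact on $H^s$, and $R_0$ is meromorphic there. For a $0$-form on $X_-$ we have $\lambda R_0\alpha=\alpha-d^*R_0d\alpha$.

For a $1$-form $\alpha$ on $X_+$, extend $\tau\alpha$ to a form $e$ supported near $Y$ and put $\beta=-u\sigma e$. Then $\alpha_1=\alpha-d^*\beta$ satisfies $\tau\alpha_1=0$, and
$$R_0\alpha=d^*R_0\beta+\lambda^{-1}(\alpha_1-d^*R_0d\alpha_1-dR_0d^*\alpha_1).$$
In both formulas the right side uses only non-exceptional degrees. The pole is identified by the spectral theorem.
\end{proof}

In particular the Hodge decompositions of $\Box_\pm$ hold in $\cA$. Therefore (1.4) is the cohomology sequence obtained by restricting the complex $\{\alpha\in\cA:\tau_+\alpha=\tau_-\alpha\}$ to $X_-$. This justifies its exactness.

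We next fix some notation for determinants. Call an operator on smooth sections over $Y$ \emph{negligible} if it maps $H^s$ continuously to $C^\infty$ for some $s$. Negligible operators form a two-sided ideal in the continuous operators on $C^\infty$. They are of trace class on $H^s$ for large $s$, and their traces and Fredholm determinants do not depend on $s$.

A \emph{pair} consists of continuous operators $L,L'$ with $L-L'$ negligible. We put
$$\rtr L=\Tr(L-L'),\qquad \rdet L={\det}_{\rm Fr}(LL'^{-1}),$$
the latter when $L$ and $L'$ are invertible. Then $\rtr$ vanishes on commutators of pairs, $\rdet$ is multiplicative, and $\partial_\lambda\log\rdet L=\rtr(L^{-1}\dot L)$ for holomorphic families. If $e$ is an idempotent pair, differentiation in $t$ gives
$$\rdet(1-e+te)=t^{\rtr e}\quad(t>0),\qquad \rdet\bigl(1+t\,eL(1-e)\bigr)=1. \eqno(2.2)$$

For $\alpha\in\cA$ put
$$\cB\alpha=(\tau_+\alpha,\ \nu_-d\alpha,\ \tau_+d^*\alpha,\ \nu_-\alpha),\qquad
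\cC\alpha=(\tau_-\alp,\ \nu_+d\alpha,\ \tau_-d^*\alpha,\ \nu_+\alpha),$$
and $\cJ=\cB-\cC$. Together $\cB\alpha$ and $\cC\alpha$ are equivalent to the Cauchy data on the two sides, so they can be prescribed arbitrarily. The domain of $\Box_0$ is described by $\cB\alpha=0$, and the domain of $\Box$ on $X$ by $\cJ\alpha=0$.

Let $\lambda>0$. The problem $(\Box+\lambda)\alpha=0$, $\cJ\alpha=x$ has a unique solution in $\cA$, namely
$$Kx=e-R(\Box+\lambda)e\qquad\text{for any $e\in\cA$ with }\cJ e=x.$$
In the same way $R_0$ gives the unique solution $K_0x$ with $\cB K_0x=x$. Put $Q=\cB K$. Then $Q$ is invertible with inverse $\cJ K_0$, and uniqueness gives
$$E:=R_0-R=-KQ^{-1}\cB R,\qquad \dot Q=-\cB RK. \eqno(2.3)$$

Now let $X'$ have the same jet as $X$. Over a collar $N$ of $Y$ we identify the two $L^2$-spaces by a unitary bundle map, so that the coefficients of $d-d'$ vanish to infinite order on $Y$. All operators are extended by zero to
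$$\mathfrak L=L^2(N)\oplus L^2(X\setminus N)\oplus L^2(X'\setminus N).$$

\begin{lemma}
(1) $Q^{-1}$ extends continuously to distributions. For some $s_0$, its norm from $H^{s_0}$ to $H^{-s_0}$ is $O(\lambda)$ as $\lambda\to\infty$.

(2) $K-K'$ maps $H^{-s}(Y)$ continuously to $\mathfrak L$ for every $s$, and its values are smooth near $Y$. Also $\cB R-\cB R'$ maps $\mathfrak L$ continuously to $C^\infty(Y)$.

(3) $Q-Q'$ is smoothing, and $\rdet Q=1+O(\lambda^{-\infty})$ as $\lambda\to\infty$.
\end{lemma}

\begin{proof}
By (1.2), the difference $(\Box\alpha,\beta)-(\alpha,\Box\beta)$ on $X_\mp$ equals
$$\pm\bigl\{(\tau\alpha,\nu d\beta)-(\nu d\alpha,\tau\beta)+(\tau d^*\alpha,\nu\beta)-(\nu\alpha,\tau d^*\beta)\bigr\}.$$
The sum over the two sides is $(\cC\alpha,I\cB\beta)-(I\cB\alpha,\cC\beta)$ for a constant invertible matrix $I$. Hence $I^*\cC K_0$ is symmetric, and $Q^{-1}=1-\cC K_0$ extends to distributions by duality. Since $\|R_0\|\le\lambda^{-1}$, we have $\|K_0x\|\le C\|x\|_{s_0}$ for $\lambda\ge1$. Apply the formula to $\alpha=K_0x$ and to an extension $\beta$ of given data $\cB\beta=y$, $\cC\beta=0$. This gives $|(\cC K_0x,Iy)|\le C\lambda\|x\|_{s_0}\|y\|_{s_0}$, which proves (1).

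Taking instead $\alpha=Kx$ and $\beta=R\gamma$ with $\gamma$ smooth, we see that $\cB R$ equals $K^*$ up to a constant invertible matrix. Thus $K$ is a combination of layer potentials. The standard estimates for the resolvent kernel give, for $\lambda$ bounded below,
$$|\nabla^lK'x|\le C|u|^{-l_0}e^{-c\sqrt\lambda|u|}\|x\|_{-s}\qquad\text{off }Y,$$
where $l_0$ depends on $l$ and $s$. Let $\chi\in C_c^\infty(N)$ equal $1$ near $Y$. Then
$$Kx-\chi K'x=-R\bigl([\Box,\chi]K'x+\chi(\Box-\Box')K'x\bigr).$$
The coefficients of $[\Box,\chi]$ and $\Box-\Box'$ vanish to infinite order on $Y$. So the right side is smooth on $X$, and each of its Sobolev norms is $O(\lambda^{-\infty})\|x\|_{-s}$. This proves the first half of (2), and the second half follows by taking adjoints. It also shows that $Q-Q'$ is $O(\lambda^{-\infty})$ from $H^{-s}$ to $H^s$ for every $s$. By (1), $(Q-Q')Q'^{-1}$ is then $O(\lambda^{-\infty})$ in the trace norm on $H^{s_0}$.
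\end{proof}

\begin{lemma}
$E-E'$ is a smooth family of trace class operators on $\mathfrak L$, and
$$\Tr(E-E')=\partial_\lambda\log\rdet Q.$$
\end{lemma}

\begin{proof}
Put $Z=\cB R$. By (2.3),
$$E'-E=(K-K')Q^{-1}Z+K'(Q^{-1}-Q'^{-1})Z+K'Q'^{-1}(Z-Z').$$
By Lemma 2.2, each term factors through a trace class inclusion of Sobolev spaces on $Y$, smoothly in $\lambda$. In each term we may move the first factor to the end without changing the trace. The three resulting operators on $Y$ are negligible. Their sum is
$$Q^{-1}ZK-Q'^{-1}Z'K'=-Q^{-1}\dot Q+Q'^{-1}\dot Q'. \qedhere$$
\end{proof}

\begin{lemma}
$P_q(\lambda)$ is invertible, $P_q-P'_q$ is smoothing, and
$$\rdet Q_q=\rdet P_q\cdot\rdet P_{q-1}.$$
\end{lemma}

\begin{proof}
Let $\cM^q=\{m\in\cA^q:(d^*d+\lambda)m=0\}$. Its elements satisfy $d^*m=0$ and $\nu m=\lambda^{-1}b^*\nu dm$. Every solution of $(\Box+\lambda)\alpha=0$ in $\cA^q$ is uniquely of the form
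$$\alpha=m-\lambda^{-1}dm_1,\qquad m\in\cM^q,\quad m_1=d^*\alpha\in\cM^{q-1}.$$
On either side of $Y$,
$$\tau\alpha=\tau m-\lambda^{-1}b\tau m_1,\quad \nu d\alpha=\nu dm,\quad \tau d^*\alpha=\tau m_1,\quad \nu\alpha=\lambda^{-1}(b^*\nu dm-\nu dm_1).$$
Let $\cB_1,\cJ_1$ consist of the first two components of $\cB,\cJ$. The formulas say that
$$\cB\alpha=L(\cB_1m,\cB_1m_1),\qquad \cJ\alpha=L(\cJ_1m,\cJ_1m_1).$$
Here $L$ and its inverse are matrices of differential operators, and they are the same for $X$ and $X'$. Hence $\cB_1$ and $\cJ_1$ are isomorphisms of $\cM^q$ onto $\cT^q\oplus\cT^q$. With $M_q=\cB_1\cJ_1^{-1}$ we obtain $Q_q=L(M_q\oplus M_{q-1})L^{-1}$.

If $\cJ_1m=(f,0)$, then $\nu m$ and $\nu dm$ have no jump. By (2.1), $(\Box+\lambda)m=d^*\iota f$ as distributions on $X$. So the upper left entry of $M_q$ is $P_q$.

If $\cB_1m=(0,g)$, then $m$ vanishes on $X_+$ by uniqueness. So the lower right entry of $M_q^{-1}$ is the identity. Block elimination now writes $M_q$ as the product of $P_q\oplus1$ and two unipotent triangular matrices. The lemma follows from (2.2).
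\end{proof}

Put
$$\Phi(\lambda)=\sum_q(-1)^q\log|\rdet P_q(\lambda)|=\sum_q(-1)^{q+1}q\log|\rdet Q_q(\lambda)|.$$
Fix an integer $l>n$, and let $\mathcal Df=\partial_\lambda^l(\lambda f)$. The operator
$$\mathcal DR_0=(-1)^{l+1}l!\,\Box_0(\Box_0+\lambda)^{-l-1}$$
vanishes on $\Ker\Box_0$, so it is of trace class by (1.3). The same holds for $\mathcal DR$, and the definition of $F$ gives $\mathcal D\dot F=\sum_q(-1)^{q+1}q\Tr\mathcal DE_q$. By Lemma 2.3, $\mathcal DE'_q$ is then of trace class and
$$\mathcal D(\dot F-\dot\Phi)=\sum_q(-1)^{q+1}q\,\Tr\mathcal DE'_q. \eqno(2.4)$$
The right side is $\mathcal D\dot F'$. Therefore $F-F'-\Phi=a\log\lambda+w(\lambda)$ for a constant $a$ and a polynomial $w$.

It remains to find $w(0)$. By (1.3), $F$ has an expansion as $\lambda\to\infty$ in the terms $\lambda^{-k/2}(\log\lambda)^e$ with $e\le2$. Only the terms with $k=0$ in (1.3) contribute to the power $\lambda^0$. Their contribution to the zeta function is
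$$a_0\lambda^{-s}+a_0'\,\Gamma(s)^{-1}\partial_s\bigl(\Gamma(s)\lambda^{-s}\bigr).$$
Its coefficient of $s$ is $a_0'\bigl(\frac12\log^2\lambda+\frac{\pi^2}{6}\bigr)$ plus a multiple of $\log\lambda$. Thus, as $\lambda\to\infty$,
$$\text{the constant term of $F$ is $\pi^2/3$ times its coefficient of $\log^2\lambda$.} \eqno(2.5)$$
Since $\Phi\to0$ by Lemma 2.2, $F-F'$ has no term $\log^2\lambda$. Hence $w(0)=0$, and Theorem 1.1 is proved.

\section{Proof of Theorem 1.2}

We have to find the constant term of $\Phi$ at $\lambda=0$. Define
$$\kappa:\cT^q\to\cH_+^{q+1},\qquad \kappa\tau_+e=\Pi_+de.$$
Then $\kappa b=0$, $\delta=\kappa\tau$, and $(\kappa f,\varphi)=-(f,\nu\varphi)$ for $\varphi\in\cH_+$. The formal adjoint of $\delta$ is $\delta^*\varphi=\Pi_-d^*e$, where $e$ is any form on $X_-$ with $\nu e=\nu\varphi$. It maps $\cH_+$ continuously to $\cH_-$.

Let $Z^q=\Ker b\subset\cT^q$. Let $Z_1^q=\tau\cH^q_-+\im b$ be the space of tangential parts of closed forms on $X_-$.

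We use the following facts about Toeplitz operators. They are the operators $SLS$ on $Z^0$, where $S$ is the Szeg\H o projection and $L$ is a classical pseudodifferential operator.
\begin{itemize}
\item They form an algebra, with a symbol calculus on a half-line bundle $\Sigma\subset T^*Y$. Elliptic ones have parametrices, and self-adjoint elliptic ones of positive order have an orthonormal basis of smooth eigenvectors [5], [6].
\item The complex powers of a positive invertible elliptic one of non-zero order are Toeplitz operators [6], [9].
\item If this order is positive, its zeta function is meromorphic on $\mathbb C$ [13].
\end{itemize}

\begin{lemma}
The space $Z_1^0$ has finite codimension in $Z^0$. Let $\Pi_\delta$ be the projection onto $\Ker\delta_0$. There are positive invertible elliptic Toeplitz operators $W_1,W_2$, of orders $-1,1$ and with scalar symbols, such that
$$W_1^{-1}W_2=\tau(\delta_0^*\delta_0+\Pi_\delta)\tau^{-1}\ \text{ on }Z_1^0,\qquad W_1^{-1}W_2=1\ \text{ on }Z^0\ominus Z_1^0 .$$
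Modulo smoothing operators they depend only on the jet along $Y$. In particular $\Det(\delta_0^*\delta_0)$ exists and equals $\Det W$, where $W=W_1^{-1/2}W_2W_1^{-1/2}$.
\end{lemma}

\begin{proof}
Extend $f\in Z^0$ to a form $e$ on $X_-$. Then $de$ is closed and $\tau de=0$. The Laplacian of the minimal extension of $d$ on $X_-$ satisfies condition $Z$ in degree $1$, because $n\ge2$. If $de$ is orthogonal to its finite dimensional kernel, then $de=d\beta$ with $\beta$ smooth and $\tau\beta=0$, so $f\in Z_1^0$. The converse is clear. By (1.2), $Z_1^0$ is therefore defined in $Z^0$ by orthogonality to finitely many smooth sections. So the orthogonal projection $S_1$ onto $Z_1^0$ differs from $S$ by a smoothing operator of finite rank.

Let $H_\pm f$ be the solution of $\Box\alpha=0$ on $X_\pm$ with Dirichlet data $f\in\cT^0$. Put $L_1=H_-^*H_-$ and $L_2=-\nu dH_+$. These are classical pseudodifferential operators whose full symbols depend only on the jet. Their principal symbols are $(2|\xi|)^{-1}$ and $|\xi|+\xi_0$, where $\xi_0=\xi(J\partial_u)$. On $\Sigma$ we have $\xi_0=|\xi|$.

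Let $\psi\in\cH^0_-$ and $f=\tau\psi$. The form $dH_+f$ is closed and coclosed, and its tangential part is $bf=0$. Hence it equals $\delta\psi$, and
$$\|\psi\|^2=(L_1f,f),\qquad\|\delta\psi\|^2=(L_2f,f).$$
We may thus take $W_1=S_1L_1S_1+S-S_1$ and $W_2=S_1L_2S_1+W_1\tau\Pi_\delta\tau^{-1}S_1+S-S_1$. The eigenvalues of $W$ are the non-zero eigenvalues of $\delta_0^*\delta_0$ together with finitely many $1$'s.
\end{proof}

From now on the inverses of $\delta^*\delta$, $i^*i$ and $jj^*$ are taken to be zero on the kernels. In each degree put
$$\Theta=\tau\delta^*\kappa,\qquad \pi=\tau(\delta^*\delta)^{-1}\delta^*\kappa.$$
These operators are continuous on $\cT^q$ by Lemma 3.1. Since $\kappa\tau=\delta$, we have
$$\pi^2=\pi,\qquad \Theta=\pi\Theta\pi,\qquad 1-\pi+\Theta\ \text{ is invertible.} \eqno(3.1)$$

\begin{lemma}
$P(\lambda)$ is holomorphic near $0$, and $P-P'$ is a holomorphic family of smoothing operators there. The inverse $P(\lambda)^{-1}$ has at most a simple pole at $0$, with residue $\Theta$.
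\end{lemma}

\begin{proof}
The operator $d^*R$ is holomorphic at $0$, since $d^*\Pi=0$. So $P$ and $P'$ are holomorphic families of classical pseudodifferential operators. Their full symbols agree for $\lambda>0$, and hence identically.

For $e\in\cA$ put
$$m(e)=e-(1+\lambda^{-1}dd^*)R_0(d^*d+\lambda)e.$$
Then $m(e)\in\cM$ and $\cB_1m(e)=\cB_1e$. By Lemma 2.1, $m(e)$ has at most a simple pole at $0$, and $dm(e)$ is holomorphic.

Given $f$, choose $e_+$ on $X_+$ with $\tau e_+=f$, and put $v(\lambda)=dm(e_+)$. Then choose $e_-$ on $X_-$, holomorphic in $\lambda$, with $\nu de_-=\nu v(\lambda)$. By the proof of Lemma 2.4,
$$P(\lambda)^{-1}f=f-\tau m(e_-).$$
The residue $z$ of $m(e_-)$ is a closed form. We must show that $z=-\delta^*\kappa f$.

On $X_+$ the operator $R_0$ commutes with $d^*$ on all smooth forms. Hence $d^*v(0)=\Pi_+d^*de_+=0$. Also $\Pi_+v(0)=\kappa f$. Let $\alpha$ be a smooth closed form on $X_-$, and extend $\tau\alpha$ to a form $\tilde\alpha$ on $X_+$. The Hodge decomposition gives $d\tilde\alpha=\delta\Pi_-\alpha+d\beta$ with $\tau\beta=0$. By (1.2) on $X_-$ we have $\lambda(m(e_-),\alpha)=(\nu v(\lambda),\tau\alpha)$. Letting $\lambda\to0$ and using (1.2) on $X_+$, we find
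$$(z,\alpha)=(\nu v(0),\tau\alpha)=-(v(0),d\tilde\alpha)=-(\kappa f,\delta\Pi_-\alpha)=-(\delta^*\kappa f,\alpha). \qedhere$$
\end{proof}

The next lemma uses only (3.1) and the conclusions of Lemma 3.2.

\begin{lemma}
The operator $G=P(0)+\pi$ is invertible, $(\pi,\pi')$ and $(\Theta,\Theta')$ are pairs, and
$$\rdet P(\lambda)=\lambda^{\rtr\pi}\,\frac{\rdet G}{\rdet(1-\pi+\Theta)}\,\bigl(1+O(\lambda)\bigr)\qquad(\lambda\to0).$$
\end{lemma}

\begin{proof}
Expanding $PP^{-1}=P^{-1}P=1$ at $0$ and using (3.1), we get
$$P(0)\pi=\pi P(0)=0,\qquad \pi\dot P(0)\Theta=\pi.$$
Hence $\widetilde P(\lambda)=P(\lambda)(1-\pi+\lambda^{-1}\Theta)$ and its inverse are holomorphic at $0$, and
$$\widetilde P(0)=P(0)+\dot P(0)\Theta=\bigl(1+(1-\pi)\dot P(0)\Theta\bigr)G.$$
So $G$ is invertible. The operator $\Theta-\Theta'$ is the residue of $P^{-1}(P'-P)P'^{-1}$, and is therefore negligible. So is
$$\pi-\pi'=\pi(1-\pi')-(1-\pi)\pi'=\pi\bigl(P'(0)-P(0)\bigr)G'^{-1}-G^{-1}\bigl(P(0)-P'(0)\bigr)\pi'.$$
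The formula now follows from (2.2).
\end{proof}

\begin{lemma}
In degree $q$ we have $\rdet(1-\pi+\Theta)=\Det(\delta_q^*\delta_q)/\Det(\delta_q'^*\delta'_q)$.
\end{lemma}

\begin{proof}
For $q\ge1$, $\pi$ has finite rank and the claim is linear algebra. Let $q=0$, and extend $W_1,W_2,W$ by the identity on $\Ker S$. The operators $1-\pi+\Theta$ and $W_1^{-1}W_2$ preserve $Z_1^0$, agree on it, and induce the identity on $\cT^0/Z_1^0$. By (2.2) with $e=S_1$, they have the same $\rdet$.

By the symbol calculus $W_1^{1/2}-W_1'^{1/2}$ is smoothing, so this common value is $\rdet W$. Put $W(t)=W'+t(W-W')$ on $Z^0$. As $W-W'$ is smoothing,
$$\Tr W^{-s}-\Tr W'^{-s}=-s\int_0^1\Tr\bigl((W-W')W(t)^{-s-1}\bigr)\,dt$$
is entire. Its derivative at $s=0$ is $-\log\rdet W$.
\end{proof}

It remains to compute the alternating product of the $\rdet G_q$.

\begin{lemma}
There are operators $U_q,V_q$ on $\cT^q$ which differ from the identity by continuous operators of finite rank and have the following properties.

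(1) $\det U_q=\Det(j_qj_q^*)^{-1}$ and $\det V_q=\Det(i_{q+1}^*i_{q+1})^{-1}$.

(2) $\widehat G=VGU$ commutes with $b$.

(3) On the cohomology of $(\cT,b)$, the operator $\widehat G-1$ is nilpotent and has finite rank.
\end{lemma}

\begin{proof}
Let $h$ be the value of $d^*R$ at $\lambda=0$, so that $d_Xh+hd_X=1-\Pi$ on currents. Put $\kappa_X=-\Pi\iota$. Then $P(0)f=\tau_+h\iota f=f+\tau_-h\iota f$, and (2.1) gives
$$d\,h\iota f=\kappa_Xf+h\iota bf\quad\text{in }\cA. \eqno(3.2)$$
We apply $\tau_+$ and $\Pi_+$ to (3.2). The form $h\iota bf$ is coexact on $X$, so it is orthogonal to $\cH_+$, whose elements are closed on $X$. We obtain
$$bP(0)-P(0)b=\tau\kappa_X,\qquad \kappa P(0)=i^*\kappa_X. \eqno(3.3)$$
A form $\psi\in\cH_-$ is coclosed on $X$ and satisfies $d_X\psi=-\iota\tau\psi$. Hence
$$h\iota\tau\psi=\Pi\psi-\psi,\qquad P(0)\tau\psi=\tau j^*\psi. \eqno(3.4)$$
If $bf=0$ and $e$ extends $f$ to $X_+$, then $\kappa_Xf=\Pi de$ by (2.1), and $de-\kappa f$ is exact on $X$. Thus
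$$\kappa_X=i\kappa\quad\text{on }Z^q. \eqno(3.5)$$

Define $\mathsf x=\tau h:\cH_+^{q+1}\to\cT^q$ and $\mathsf y=\Pi_-h\iota:\cT^q\to\cH^q_-$. For $\varphi\in\cH_+$ the form $h\varphi$ is continuous across $Y$, and $dh\varphi=\varphi-\Pi\varphi$. Together with (3.2) and (3.4) this gives
$$b\mathsf x=-\tau i,\qquad\kappa\mathsf x=1-i^*i,\qquad \mathsf yb=-j\kappa_X,\qquad \mathsf y\tau=jj^*-1. \eqno(3.6)$$
Put
$$V=1+\mathsf x(i^*i)^{-1}\kappa,\qquad U=1-\tau(jj^*)^{-1}\mathsf y .$$
Statement (1) follows from (3.6) and the identity $\det(1+L_1L_2)=\det(1+L_2L_1)$.

For (2), let $\Pi_1$ and $\Pi_2$ be the projections of $\cH$ onto $\im i$ and $\im j^*$. Exactness of (1.4) gives $\Pi_1+\Pi_2=1$, $(i^*i)^{-1}\kappa\pi=0$ and $\pi\tau j=0$. Also $b\pi=\pi b=0$. By (3.3), (3.4) and (3.6),
$$[b,V]G=-\tau\Pi_1\kappa_X,\qquad [b,G]=\tau\kappa_X,\qquad G[b,U]=-\tau\Pi_2\kappa_X .$$
Since $i\delta=0$, the operator $V$ is the identity on $Z_1$, which contains $\tau\cH$. For the same reason (3.5) gives $\kappa_XU=\kappa_X$. Therefore
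$$[b,VGU]=\tau(-\Pi_1+1-\Pi_2)\kappa_X=0.$$

For (3), note that $\cH_-=\Ker j^*\oplus\im j$. If $\psi\in\Ker j^*$, then $U$, $G$ and $V$ all fix $\tau\psi$. If $\psi\in\im j$, then $U\tau\psi=\tau(jj^*)^{-1}\psi$, so $\widehat G\tau\psi=\tau\omega$ with $\omega=j^*(jj^*)^{-1}\psi$. Since $j\omega=\psi$, the form $\omega-\psi$ is exact on $X_-$. Hence $\widehat G-1$ maps $Z_1$ into $\im b$.

Now let $f\in Z^q$, and put $\varphi=(i^*i)^{-1}i^*\kappa_Xf$. By (3.5), $i\varphi=\kappa_Xf$. We have $(U-1)f\in\tau\cH_-$, and $VG$ maps $\tau\cH_-$ into $Z_1$. So, modulo $Z_1$,
$$\widehat Gf\equiv VGf\equiv P(0)f+\mathsf x\varphi=f+\tau_-(h\iota f+h\varphi).$$
On $X_-$ the differential of $h\iota f+h\varphi$ is $\kappa_Xf-i\varphi=0$. Hence $\widehat G-1$ maps $Z$ into $Z_1$, and its square is zero on cohomology. Its rank there is finite, because $Z^0/Z^0_1$ is finite dimensional and so is $Z_1^q/\im b$ for $q\ge1$.
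\end{proof}

\begin{lemma}
Let $L$ be an invertible chain map of $(\cT,b)$ with $L-1$ negligible. Suppose that the induced maps $[L]_q$ on cohomology differ from the identity by operators of finite rank. Then
$$\prod_q({\det}_{\rm Fr}L_q)^{(-1)^q}=\prod_q(\det[L]_q)^{(-1)^q}.$$
\end{lemma}

\begin{proof}
For $\mu\ne1$ and $k$ large, $\cT$ is the direct sum of the subcomplexes $\Ker(L-\mu)^k$ and $\im(L-\mu)^k$. The first is finite dimensional, and its cohomology is the generalized $\mu$-eigenspace of $[L]$. So the alternating sums of the multiplicities of $\mu$ for $L$ and for $[L]$ agree. By Lidskii's theorem, a Fredholm determinant is the absolutely convergent product of the eigenvalues.
\end{proof}

Lemmas 3.5 and 3.6, applied to $L=\widehat G\widehat G'^{-1}$, give $\prod_q(\rdet\widehat G_q)^{(-1)^q}=1$. By Lemma 3.3,
$$\Phi(\lambda)=\Phi_0+\text{const}\cdot\log\lambda+o(1)\qquad(\lambda\to0).$$
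Since $\cH^0_+=\cH^n_-=0$, Lemmas 3.3, 3.4 and 3.5(1) account for every term of (1.5), and we find
$$\Phi_0=-2\log T(\cH)+2\log T(\cH'). \eqno(3.7)$$
On the other hand, Theorem 1.1 gives $\Phi_0=F(0)-F'(0)$, and by definition
$$F(0)=2\bigl\{\log T(X_-)+\log T(X_+)-\log T(X)\bigr\}. \eqno(3.8)$$
So $c(Y)=-\frac12F(0)-\log T(\cH)$ has the same value for $X$ and $X'$. This proves Theorem 1.2.

\section{Computation of the constant term in Theorem 1.2}

Assume that $Y$ has a product collar. We compare $X$ with the infinite cylinder $X'=\mathbb R\times Y$, cut at $u=0$.

Cartan's formula for the antiholomorphic vector field $\partial_u+\sqrt{-1}\,J\partial_u$ gives $d\sigma^*+\sigma^*d=\partial_u-A$. Also $d\sigma+\sigma d=0$. For tangential forms $f,g$ depending on $u$, it follows that
$$d(f+\sigma g)=bf+\sigma\bigl((\partial_u-A)f-bg\bigr).$$
The operator $A$ is symmetric and commutes with $b$ and $b^*$. With $\Box_b=bb^*+b^*b$ we obtain
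$$B^2=A^2+\Box_b,\qquad\Box'=-\partial_u^2+B^2 .$$
The non-zero spectrum of $\Box_b$ is bounded away from $0$ by Kohn's closed range theorem [14]. Since $\Box_b$ commutes with the elliptic operator $B^2$, its bounded functions preserve every Sobolev space. In particular the cohomology of $(\cT,b)$ is the smooth part of $\Ker\Box_b$.

On the cylinder we take $\cA'$ to consist of the piecewise smooth forms with all derivatives in $L^2$. For $\lambda>0$ the resolvents $R'$ and $R_0'$ commute with $B^2$, so they preserve $\cA'$. Therefore Lemmas 2.2--2.4 and formula (2.4) hold with the same proofs. The kernel of $R'$ is $e^{-|u-v|\omega}/2\omega$, where $\omega=\sqrt{B^2+\lambda}$. Hence
$$P'(\lambda)=\frac{\omega-A}{2\omega},\qquad P'(\lambda)^{-1}=\frac{2\omega(\omega+A)}{\Box_b+\lambda}. \eqno(4.1)$$
On $\Ker B$ we have $P'=\frac12$, so $P'$ is holomorphic at $0$. Let $\pi'$ be the projection onto the part of $\Ker\Box_b$ on which $A>0$. Then (3.1) and Lemma 3.2 hold for the cylinder with $\Theta'=4A^2\pi'$, and so Lemma 3.3 applies.

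Since $\pi-\pi'$ is negligible, $\pi'$ has finite rank for $q\ge1$, and its range has finite codimension in $Z^0$ for $q=0$. Modulo smoothing operators, the operators $L_1,L_2$ of Lemma 3.1 are $(2|B|)^{-1}$ and $|B|+A$. On $\im\pi'$ these equal $(2A)^{-1}$ and $2A$. So the proof of Lemma 3.4 applies with $S_1'=\pi'$, and with $4A^2\pi'$ in place of $\delta'^*\delta'$.

Finally, $G'=P'(0)+\pi'$ is a chain map. On $\Ker\Box_b$ it equals $1$ where $A\ne0$, and $\frac12$ on $\Ker B$. Put $\chi_0=\sum_q(-1)^q\dim\Ker(B^2|_{\cT^q})$. Applying Lemma 3.6 to $\widehat GG'^{-1}$, we obtain in place of (3.7)
$$\Phi_0=-2\log T(\cH)+\chi_0\log2+\sum_q(-1)^q\log\Det\bigl(4A^2\pi'|_{\cT^q}\bigr). \eqno(4.2)$$

Let $z(s)=\sum_q(-1)^q\Tr(|B|^{-s}|_{\cT^q})$, with the kernel omitted. Since $Y$ has odd dimension, $z(0)+\chi_0=0$, and $\eta(s)$ is regular at $0$ [1]. Write $z_1,\eta_1$ for the derivatives of $z,\eta$ at $0$.

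The operator $b+b^*$ is odd, so $\eta(s)=\sum_q(-1)^q\Tr(A|B|^{-s-1}|_{\cT^q})$. The joint eigenspaces of $A$ and $\Box_b$ with $\Box_b\neq0$ are acyclic complexes, so they contribute nothing to $z$ or $\eta$. Hence the alternating sum of the zeta functions of $A\pi'$ is $\frac12(z(s)+\eta(s))$. The last term of (4.2) is therefore $(z(0)+\eta(0))\log2-z_1-\eta_1$, and
$$\Phi_0=-2\log T(\cH)+\eta(0)\log2-z_1-\eta_1. \eqno(4.3)$$

We now evaluate the right side of (2.4) on each eigenspace of $B^2$. There (2.3) and the factorization in Lemma 2.4 are identities between operators of finite rank. They give
$$\sum_q(-1)^{q+1}q\Tr E_q'=\partial_\lambda\sum_q(-1)^q\log\det P'_q.$$
By (4.1),
$$\lambda\partial_\lambda\log P'=\frac12+\frac{A}{2\omega}-\frac{\lambda}{2\omega^2}.$$
Let $H(\lambda)$ be the sum, over the non-zero eigenvalues $\mu$ of $B$, of $\mu(\mu^2+\lambda)^{-1/2}$ minus its Taylor polynomial of degree $l-1$ at $\lambda=0$. Integrating (2.4), we find a constant $a$ and a polynomial $w$ such that
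$$F=\Phi-\frac12\sum_q(-1)^q\log\Det(B^2|_{\cT^q}+\lambda)+\frac12\int_0^\lambda H(t)\frac{dt}t+a\log\lambda+w(\lambda). \eqno(4.4)$$

The small time expansion of $\Tr(Be^{-tB^2})$ gives an expansion of $\partial_\lambda^lH$, and hence of $H$, as $\lambda\to\infty$. For $-l<\operatorname{Re}s<1-l$, termwise integration gives
$$\int_0^\infty\lambda^{s-1}H(\lambda)\,d\lambda=\frac{\Gamma(s)\Gamma(\frac12-s)}{\Gamma(\frac12)}\,\eta(-2s).$$
Near $s=0$ the right side equals $\eta(0)/s+2\eta(0)\log2-2\eta_1+O(s)$. The pole is simple. So, as $\lambda\to\infty$, the third term of (4.4) contains no $\log^2\lambda$, and its constant term is $\eta(0)\log2-\eta_1$.

The first two terms of (4.4) contain neither $\log^2\lambda$ nor a constant as $\lambda\to\infty$. By (2.5), the constant term of $F$ is therefore zero, and $w(0)=\eta_1-\eta(0)\log2$. Letting $\lambda\to0$ in (4.4) now yields
$$F(0)=\Phi_0+z_1+\eta_1-\eta(0)\log2. \eqno(4.5)$$
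By (4.3) and (4.5), $F(0)=-2\log T(\cH)$. In view of (3.8), this is Theorem 1.3.

\section{Proof of Theorem 1.4}

We apply (4.5) to $X_r$, and mark the objects of $X_r$ with the index $r$. Only $\Phi_0$ depends on $r$ on the right side. Also $-2z_1=\sum_q(-1)^q\log\Det(B^2|_{\cT^q})$. By (3.8), it is therefore enough to prove that $\Phi_{0,r}\to0$.

The essential spectrum of $\Box$ on $X_{\pm,\infty}$ begins at the lowest eigenvalue of $B^2$. By hypothesis these two Laplacians thus have a positive lower bound. Localizing on $X_r$ with cutoff functions $\chi_-^2+\chi_+^2=1$ whose gradients are $O(1/r)$, we get $\Box_r\ge c_0>0$ for all large $r$.

Choose $\rho>0$ smaller than $c_0$ and smaller than the non-zero spectra of $B^2$ and $\Box_b$. Let $\chi_r(u)$ equal $1$ for $|u|\le r-1$ and $0$ for $|u|\ge r$, with derivatives bounded independently of $r$. For $|\lambda|\le\rho$,
$$d^*R_r\iota f-\chi_rd^*R'\iota f=-R_r[\Box,\chi_r]\,d^*R'\iota f .$$
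The right side has $L^2$-norm $O(e^{-cr})\|f\|_{-s}$ for every $s$, and it solves the homogeneous equation near $Y$. By elliptic regularity, $P_r(\lambda)-P'(\lambda)\to0$ in the topology of smoothing operators, uniformly for $|\lambda|\le\rho$. Hence, in each degree, the function
$$g_r(\lambda)={\det}_{\rm Fr}\bigl(P_r(\lambda)P'(\lambda)^{-1}\bigr)$$
is holomorphic for $0<|\lambda|\le\rho$, is meromorphic at $0$, and tends to $1$ uniformly on $|\lambda|=\rho$.

By Lemma 3.3, the order of $g_r$ at $0$ is the integer $\Tr(\pi_r-\pi')$. We show that it is zero for large $r$. Let $\Pi_b$ be the projection onto $\Ker\Box_b$. The operator $\pi_r-\pi'$ kills $\im b$ and takes values in $\Ker b$, so
$$\Tr(\pi_r-\pi')=\Tr\Pi_b(\pi_r-\pi')\Pi_b .$$
Since $\Box_r$ is invertible, we have $U=V=1$ in Lemma 3.5. So $G_r-1$ is nilpotent of finite rank on cohomology, while $G'$ is the identity there. Thus $\Tr\Pi_b(G_r-G')\Pi_b=0$, and
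$$\Tr(\pi_r-\pi')=-\Tr\Pi_b\bigl(P_r(0)-P'(0)\bigr)\Pi_b\longrightarrow0 .$$
Therefore $g_r$ is holomorphic on the whole disc for large $r$. By the maximum principle $g_r(0)\to1$ in every degree. Hence $\Phi_{0,r}\to0$, and Theorem 1.4 follows.

\end{document}
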